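# Saving One Variable in First-Order Logic on Words is Hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how the length of a first-order sentence about finite words depends on the number of variables it may use. Three variables suffice for every first-order property of words, but the known translations have non-elementary cost. Grohe and Schweikardt [8] proved that going from four variables to three costs at least one exponential. They left open whether it costs more, and what happens beyond four variables. We settle both questions. For every $k\ge 3$ there are sentences over a binary alphabet, with $k+1$ variables and length $O(h)$, whose equivalents with $k$ variables have length at least a tower of $h$ twos. The bound is unconditional, and it is optimal up to a constant factor in the height. It follows that the McNaughton–Papert translation from first-order logic to star-free expressions is inherently non-elementary.

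## 1 Introduction

First-order logic over words is a basic specification language with several equivalent presentations. It defines the same languages as star-free expressions [13], as linear temporal logic [11], and as its own three-variable fragment [10]. The number of variables matters because a sentence of length $s$ with $k$ variables can be evaluated on a word of length $n$ in $O(sn^k)$ steps. All known ways of reducing this number, however, increase the length by a tower of exponentials.

For translations into temporal logic this cost is unavoidable. Stockmeyer [16] showed that the shortest model of a sentence can have non-elementary length, whereas a satisfiable temporal formula has a model of exponential length. This argument does not apply to three-variable sentences or star-free expressions, since they too can force such long models.

Grohe and Schweikardt [8] studied the question using the games of Adler and Immerman [1]. They proved that four variables are exponentially more succinct than three on unlabelled linear orders, where one exponential is also an upper bound. For words they left two problems open. Is the gap between four and three variables only exponential? Are there further gaps above four variables? To our knowledge their bound has remained the best unconditional one.

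We show that every additional variable beyond the third gives a non-elementary saving. For each $k\geq 3$, the worst-case cost of passing from $k+1$ variables to $k$ is a tower whose height is linear in the length of the sentence. This holds even if the $k$-variable sentence may share subformulas and use arbitrary numerical predicates.

Our starting point is the lower bound of Atig, Bouajjani, Narayan Kumar and Saivasan [3] for model checking multi-pushdown systems. Following Stockmeyer [16] and Cachat and Walukiewicz [4], they use *nested counters*, in which every digit carries its address as a smaller counter. Two such counters can be compared without scanning them in step: one picks a digit in each, independently, and compares the addresses recursively. In [3] this keeps the number of context switches small. Here it lets a short formula with four variables compare numbers of tower size. Similar encodings were used by Frick and Grohe [6], and by Grohe and Schweikardt [7], for lower bounds that rest on complexity assumptions.

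To avoid such assumptions we turn to circuit complexity. Rossman [15] used Håstad's switching lemma [9] and a planted clique to separate the variable hierarchy on ordered graphs. Amano [2] obtained nearly optimal exponents by passing to hypergraphs, and Li, Razborov and Rossman [12] developed the method for general patterns. Section 4 adapts their method. Quoting the clique bound would lose a constant factor in the number of variables, so we give a direct proof that distinguishes $k$ from $k+1$.

## 2 Preliminaries

Unless another alphabet is named, words are over $\{0,1\}$. Sentences are evaluated on non-empty finite words, and variables range over positions.

**Definition 1.** Formulas of $\mathrm{FO}$ are built from the atoms $x<y$, $x=y$ and "position $x$ carries $1$" using $\neg$, $\lor$ and $\exists$. The other connectives and $\forall$ are abbreviations. The fragment $\mathrm{FO}^k$ allows only $k$ variable names, which may be quantified repeatedly. The logic $\mathrm{FO}^k[\mathrm{Num}]$ also allows arbitrary *numerical predicates*, that is, relations on positions that depend only on the length of the word.

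The *length* of a formula is its number of symbols. Its *size* is its number of distinct subformulas, which is at most its length.

**Definition 2.** *Star-free expressions* are built from $\emptyset$, the empty word and the letters using union, complement and concatenation.

**Notation.** We put $\mathsf{Tow}(0)=1$ and $\mathsf{Tow}(h+1)=2^{\mathsf{Tow}(h)}$. We write $[N]$ for $\{0,\dots,N-1\}$. Logarithms are in base two.

A *restriction* fixes some inputs of a Boolean function and leaves the others free. A *balanced restriction with parameter $r$* treats the inputs independently. It leaves each one free with probability $r$, and otherwise fixes it to a uniformly random bit. We use the switching lemma in the following form (see [14, Chapter 4]).

**Theorem 3 (Håstad).** *Let $f$ be a disjunction of conjunctions of at most $d$ literals each. After a balanced restriction with parameter $r$, the probability that $f$ has no decision tree of depth at most $d$ is at most $(5rd)^d$.*

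## 3 Succinctness over Words

**Definition 4.** For $k\ge3$, let $\mathrm{gap}_k(n)$ be the least $L$ such that every $\mathrm{FO}^{k+1}$ sentence of length at most $n$ has an equivalent $\mathrm{FO}^k$ sentence of length at most $L$.

We first recall why $\mathrm{gap}_k(n)\le\mathsf{Tow}(O(n))$. Let all words, including the empty one, be $\equiv_0$-equivalent. Let $w\equiv_{q+1}w'$ if the two words lie in the same languages $CaC'$, where $a$ is a letter and $C,C'$ are $\equiv_q$-classes. By the usual Ehrenfeucht–Fraïssé argument, $\equiv_q$-equivalent words satisfy the same sentences of quantifier depth $q$ (see [17]).

If $\equiv_q$ has $c$ classes, each with a star-free expression of length at most $L$, then $\equiv_{q+1}$ has at most $2^{2c^2}$ classes, each with an expression of length $O(c^2L)$. So a sentence of length $n$ has a star-free expression of length $\mathsf{Tow}(O(n))$.

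An expression $E$ in turn yields an $\mathrm{FO}^3$ formula $\psi_E(x,y)$ which says, for $x\le y$, that the factor from $x$ to $y$ matches $E$. The only non-trivial case is a concatenation $EF$, for which we take
$$\exists z\,\bigl(x\le z<y\land\psi_E(x,z)\land\exists x\,(x=z+1\land\psi_F(x,y))\bigr).$$
We add the disjunct $\psi_E(x,y)$ if $F$ matches the empty word, and $\psi_F(x,y)$ if $E$ does. Each formula is needed under at most six renamings of the variables. Hence $E$ is equivalent to an $\mathrm{FO}^3$ sentence of size $O(|E|)$ and length $2^{O(|E|)}$. This gives the upper bound.

The known lower bound is the following [8].

**Theorem 5 (Grohe and Schweikardt).** *There are $\mathrm{FO}^4$ sentences of length $O(n)$ all of whose $\mathrm{FO}^3$ equivalents have length $2^{\Omega(n)}$.*

We close the gap between these bounds at every level of the hierarchy.

**Theorem 6.** *For every $k\ge3$ there is a constant $c$ with the following property. For every $h\geq 1$ there is an $\mathrm{FO}^{k+1}$ sentence of length at most $ch$ such that every equivalent $\mathrm{FO}^k[\mathrm{Num}]$ sentence has size at least $\mathsf{Tow}(h)$. In particular, $\mathrm{gap}_k(n)=\mathsf{Tow}(\Theta(n))$.*

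Section 4 describes a problem that small sentences with $k$ variables cannot express. Section 5 expresses it with $k+1$ variables using nested counters.

## 4 A lower bound for sentences with $k$ variables

### 4.1 Tables and solutions

Fix $k\ge3$. For $\ell\ge2$ put
$$K=k\ell,\qquad m=\binom K\ell,\qquad b=\binom{(k-1)\ell+1}{\ell}.$$
Then $b\ge k$, and
$$\frac bm\le\Bigl(\frac{(k-1)\ell+1}{k\ell}\Bigr)^{\ell}\le\Bigl(1-\frac1{2k}\Bigr)^{\ell}.$$
We may therefore fix $\ell$ so large that
$$2(K+1)(k+1)\,b\le m. \tag{1}$$
All these numbers are constants from now on. Let $\mathcal I$ be the family of the $m$ subsets of $\{1,\dots,K\}$ with $\ell$ elements. By the choice of $b$,
$$T\subseteq\mathcal I\ \text{ and }\ |T|>b\quad\text{imply}\quad \Bigl|\bigcup T\Bigr|\ge(k-1)\ell+2. \tag{2}$$
For $v\in[N]^K$ and $I\in\mathcal I$, let $v_I\in[N]^\ell$ list the entries of $v$ with indices in $I$, in order of index.

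**Definition 7.** A *cell* is a pair $(I,a)\in\mathcal I\times[N]^\ell$. A *table* $X$ assigns a bit to every cell. A *solution* of $X$ is a tuple $v\in[N]^K$ such that $X(I,v_I)=1$ for all $I\in\mathcal I$. A *layout* of length $n$ is a map $X\mapsto w_X\in\{0,1\}^n$ in which each letter of $w_X$ depends on at most one cell of $X$.

Thus a solution is a clique in a $K$-partite $\ell$-uniform hypergraph.

For the rest of this section, fix a layout of length $n$ with $N\le n\le N^\ell\log^3N$. Suppose that $\psi$ is an $\mathrm{FO}^k[\mathrm{Num}]$ sentence of size less than $\log\log N$ such that, for every table $X$,
$$w_X\models\psi\quad\text{if and only if}\quad X\text{ has a solution}. \tag{3}$$
We derive a contradiction for large $N$. All asymptotic estimates refer to $N\to\infty$ and are uniform in the layout and in $\psi$.

By adding a dummy quantifier we may assume that $\psi$ begins with $\exists$. List its subformulas as $\chi_1,\dots,\chi_s$, each after its proper subformulas. Then $s\le1+\log\log N$.

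An *instance* of a subformula is obtained by assigning positions to its free variables. We regard it as a Boolean function of the table. A *quantifier instance* is one of the form $g=\exists y\,\chi(\bar a,y)$. Its *partial disjunctions* are
$$g_i=\chi(\bar a,1)\lor\dots\lor\chi(\bar a,i),\qquad 0\le i\le n,$$
so that $g_0=0$ and $g_n=g$. Since $y$ is one of the $k$ variables, a quantifier instance mentions at most $k-1$ positions.

**Definition 8.** Let $P$ be a set of $k-1$ positions. The family $\mathcal F(P)$ consists of the following functions of $X$:

- the letters of $w_X$ at the positions in $P$;
- all partial disjunctions of all quantifier instances whose positions lie in $P$.

### 4.2 Restricting the table

Put $p=N^{-(K+1)/m}$. Let $X$ be a random table in which each cell is $1$ with probability $p$. Let $Z$ be a random set that contains each cell with probability $p^2$. All these choices are independent. Let $\rho$ be the restriction that leaves the cells in $Z$ free and fixes the others according to $X$.

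**Lemma 9.** *With probability $1-N^{-\omega(1)}$, for every $P$ there is a set $J(P)$ of at most $N^{o(1)}$ cells such that every member of $\mathcal F(P)$, restricted by $\rho$, depends only on cells in $J(P)$.*

*Proof.* Put $\kappa=p^2+2p(1-p^2)$. For large $N$ we have $p\le\kappa\le1$. We can generate $\rho$ in two steps. First fix each cell to $0$ with probability $1-\kappa$. Then apply to the remaining cells a balanced restriction with parameter $p^2/\kappa\le p$. Indeed, each cell is then free with probability $p^2$ and fixed to $1$ with probability $p(1-p^2)$.

Split the second step into $s$ independent rounds, each a balanced restriction with parameter $r=(p^2/\kappa)^{1/s}$. Put $d=\lceil\sqrt{\log N}\rceil$. Since $r\le N^{-\Omega(1/\log\log N)}$, we have $(5rd)^d=N^{-\omega(1)}$.

We maintain the following invariant. After round $j$, all instances of $\chi_1,\dots,\chi_j$, and all their partial disjunctions, have decision trees of depth at most $d$.

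Further restrictions do not increase depth, so in round $j$ only $\chi_j$ needs attention. An atomic instance depends on at most one cell, and negation preserves depth. In the other cases there are at most $(n+1)^k$ functions to consider. Before round $j$, each is a disjunction of decision trees of depth at most $d$, and hence of conjunctions of at most $d$ literals. By Theorem 3, the probability that the invariant ever fails is at most
$$s(n+1)^k(5rd)^d=N^{-\omega(1)}.$$

Suppose it does not fail, and let $g$ be a quantifier instance. Under $\rho$, the functions $g_0\le g_1\le\dots\le g_n$ form a chain. The fraction of inputs accepted by each is a multiple of $2^{-d}$, so the chain contains at most $2^d$ distinct non-zero functions. Each depends on fewer than $2^d$ cells. Thus the whole chain depends on at most $4^d$ cells.

At most $sk^k$ quantifier instances have their positions in $P$. We can therefore take $|J(P)|\le k+sk^k4^d=N^{o(1)}$. ∎

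### 4.3 Planting a solution

Choose $v\in[N]^K$ uniformly, independently of $X$ and $Z$. For $A\subseteq\mathcal I$, let $X[A]$ be the table obtained from $X$ by setting the cells $(I,v_I)$ with $I\in A$ to $1$. In particular, $v$ is a solution of $X[\mathcal I]$.

**Definition 10.** The *support* $\operatorname{supp}f$ of a Boolean function $f$ of tables is the set of those $I\in\mathcal I$ for which $f(X[A])\ne f(X[A\cup\{I\}])$ for some $A\subseteq\mathcal I$. A set $T\subseteq\mathcal I$ is *exposed* if, for some $P$, it is the union of the supports of some members of $\mathcal F(P)$.

Both notions depend on $X$ and $v$, but not on $Z$. Note that $f(X[A])$ depends only on $A\cap\operatorname{supp}f$.

**Lemma 11.** *With probability $1-o(1)$, no set $T$ with $b<|T|\le(k+1)b$ is exposed.*

*Proof.* The number of sets $T$ is constant, so fix one. Let $\mathcal E$ be the event that $T$ is exposed and that all the cells $(I,v_I)$ with $I\in T$ lie in $Z$. By independence,
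$$\Pr[\mathcal E]=p^{2|T|}\Pr[T\text{ is exposed}]. \tag{4}$$

Suppose that both $\mathcal E$ and the conclusion of Lemma 9 hold. Let $P$ witness that $T$ is exposed, and let $I\in T$. There is $f\in\mathcal F(P)$ with $I\in\operatorname{supp}f\subseteq T$. Hence $f(X[A])\ne f(X[A\cup\{I\}])$ for some $A\subseteq T$.

These two tables agree with $X$ outside $Z$, so both extend $\rho$. They differ only in the cell $(I,v_I)$, which must therefore belong to $J(P)$. We conclude that
$$\text{for some }P,\quad (I,v_I)\in J(P)\ \text{ for all }I\in T. \tag{5}$$

Now fix $X$ and $Z$ satisfying the conclusion of Lemma 9, together with the sets $J(P)$. There are at most $n^{k-1}=N^{(k-1)\ell+o(1)}$ choices of $P$. For each, there are at most $N^{o(1)}$ ways to choose a cell of $J(P)$ for every $I\in T$. By (2), such a choice prescribes at least $(k-1)\ell+2$ entries of $v$. So a random $v$ satisfies (5) with probability at most $N^{-2+o(1)}$.

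Adding the failure probability from Lemma 9 gives $\Pr[\mathcal E]\le N^{-2+o(1)}$. By (1) we have $p^{2|T|}\ge N^{-1}$. Equation (4) now shows that $T$ is exposed with probability at most $N^{-1+o(1)}$. ∎

The next lemma shows that supports grow in steps too small to cross this range of sizes.

**Lemma 12.** *If no set $T$ with $b<|T|\le(k+1)b$ is exposed, then $|\operatorname{supp}\psi|\le b$.*

*Proof.* Let $S_j(P)$ be the union of the supports of those members of $\mathcal F(P)$ that are letters or partial disjunctions of instances of $\chi_1,\dots,\chi_j$. We show by induction on $j$ that $|S_j(P)|\le b$ for every $P$.

*Base case.* Each letter depends on at most one cell. Hence $|S_0(P)|\le k-1\le b$.

*Induction.* Nothing changes unless $\chi_j=\exists y\,\chi$. Consider any instance of $\chi$, and choose a set $Q$ of exactly $k$ positions containing all the positions it mentions.

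This instance is a Boolean combination of numerical atoms, letters, and quantifier instances of earlier subformulas. The numerical atoms, which include $<$ and $=$, do not depend on the table. Each of the other components mentions at most $k-1$ positions, all in $Q$. So the support of the instance is contained in
$$\bigcup_{a\in Q}S_{j-1}(Q\setminus\{a\}),$$
which has at most $kb$ elements.

Now build $S_j(P)$ from $S_{j-1}(P)$. Take the instances $g=\exists y\,\chi(\bar a,y)$ with positions in $P$ one after another. For each, add the supports of $g_1,\dots,g_n$ in this order. Since
$$\operatorname{supp}g_i\subseteq\operatorname{supp}g_{i-1}\cup\operatorname{supp}\chi(\bar a,i),$$
each step adds at most $kb$ elements.

Every intermediate set is exposed. The first one with more than $b$ elements would have at most $(k+1)b$, which is excluded. Hence $|S_j(P)|\le b$.

Finally, $\psi$ is itself a quantifier instance with no positions. So $\operatorname{supp}\psi\subseteq S_s(P)$ for every $P$. ∎

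It remains to check that planting at most $b$ cells is unlikely to create a solution. Fix $v$ and a set $A\subseteq\mathcal I$ with $|A|\le b$. Any tuple in $[N]^K$ has at least $m-b$ of its cells untouched by the planting. By (1), the probability that $X[A]$ has a solution is at most
$$N^Kp^{m-b}=N^{-1+(K+1)b/m}\le N^{-1/2}.$$

The number of sets $A$ is constant. So for large $N$, Lemmas 11 and 12 give $X$ and $v$ such that $X[\operatorname{supp}\psi]$ has no solution. But $X[\mathcal I]$ has one, and $\psi$ takes the same value on these two tables. This contradicts (3), and we have proved the following.

**Theorem 13.** *Let $N$ be sufficiently large, and let $X\mapsto w_X$ be a layout of length between $N$ and $N^\ell\log^3N$. Every $\mathrm{FO}^k[\mathrm{Num}]$ sentence satisfying (3) has size at least $\log\log N$.*

## 5 Words, counters and formulas

We keep the constants of Section 4 and take $N=\mathsf{Tow}(h)$. We now construct a layout for which an $\mathrm{FO}^{k+1}$ sentence of length $O(h)$ satisfies (3).

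### 5.1 Nested counters

We first work over an alphabet $\Delta$ that depends only on $k$. It contains a *star* $*$, two *digits* $\mathtt d_0,\mathtt d_1$, *markers* $\#_1,\dots,\#_\ell$, and a *record letter* $\langle I,\beta\rangle$ for each $I\in\mathcal I$ and $\beta\in\{0,1\}$.

Our counters are a variant of those in [3, 4]. The main change is that the level is written in unary, so that the alphabet does not grow with $h$.

**Definition 14.** The *counter of level $j$* with value $a\in[\mathsf{Tow}(j)]$ is the following word $c_j(a)$. The word $c_0(0)$ is empty. For $j\ge1$, let $M=\mathsf{Tow}(j-1)$ and write $a=\sum_{i<M}a_i2^i$ in binary. Then
$$c_j(a)=*^j\ \ \mathtt d_{a_0}\,c_{j-1}(0)\ \ \mathtt d_{a_1}\,c_{j-1}(1)\ \cdots\ \mathtt d_{a_{M-1}}\,c_{j-1}(M-1).$$

The length $\lambda_j$ of $c_j(a)$ satisfies $\lambda_j=j+\mathsf{Tow}(j-1)(1+\lambda_{j-1})$. Its values for $j=1,2,3,4$ are $2,8,39,644$, and induction gives $\lambda_j\le3\,\mathsf{Tow}(j-1)^2$. In particular, $\lambda_h\le3\log^2N$.

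Given a table $X$, the *record* of a cell $(I,a)$ with $a=(a_1,\dots,a_\ell)$ is the word
$$\langle I,X(I,a)\rangle\ \ \#_1\,c_h(a_1)\ \cdots\ \#_\ell\,c_h(a_\ell).$$
Let $U_X$ be the concatenation of all records in a fixed order.

For a position $x$ of $U_X$, let $\operatorname{lev}(x)$ be the number of consecutive stars immediately after $x$. A *head* is a position carrying a digit or a marker. A head $x$ is followed by a counter of level $\operatorname{lev}(x)$, whose value we call the *value* of $x$.

The *children* of $x$ are the $M$ digit positions displayed in Definition 14 for this counter. A head of level $0$ has none. Each child is a head of level $\operatorname{lev}(x)-1$, and its value is its address within the counter.

### 5.2 Coding counter properties with four variables

We define five binary relations on the positions of $U_X$ by a simultaneous iteration. At stage $0$ they are all empty. The stage is written as a superscript.

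#### Implementing the comparison of levels

Put
$$\mathsf{Le}^{t+1}(x,y)\iff\neg\exists z\,\bigl[z=x+1\land z\text{ carries }{*}\land\mathsf{Le}^t(y,z)\bigr].$$
We have $\operatorname{lev}(x)>\operatorname{lev}(y)$ exactly when $x+1$ carries a star and $\operatorname{lev}(y)\le\operatorname{lev}(x+1)$. Each use of the rule lowers the sum of the two levels by one. So for $t\ge2h+1$, the relation $\mathsf{Le}^t(x,y)$ says that $\operatorname{lev}(x)\le\operatorname{lev}(y)$.

#### Implementing the child relation

Put
$$\mathsf{In}^{t+1}(x,y)\iff\neg\exists z\,\bigl[x<z\le y\land\mathsf{Le}^t(x,z)\bigr].$$
For $t\ge2h+2$, a digit position $z$ is a child of a head $x$ if and only if
$$x<z\ \land\ \mathsf{In}^t(x,z)\ \land\ \mathsf{Le}^t(x+1,z). \tag{6}$$

To see this, let $j=\operatorname{lev}(x)$. All positions inside the counter of $x$ have level less than $j$. The first head after that counter, if there is one, is a marker or the next digit of an enclosing counter, so it has level at least $j$. The first two conjuncts of (6) therefore say that $z$ lies inside the counter of $x$. In that case $j\ge1$ and $\operatorname{lev}(x+1)=j-1$, so the third conjunct selects exactly the children.

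#### Implementing equality

Two heads of the same level have different values exactly when they have children with equal values and different digits. This is the test used in [3]. We divide it into three rules so that the two children are chosen one at a time.

Write $\mathrm{dig}(z)$ if $z$ carries a digit, and $\mathrm{opp}(x,z)$ if one of $x,z$ carries $\mathtt d_0$ and the other $\mathtt d_1$. Put
$$\begin{aligned}
\mathsf{Ok}^{t+1}(x,y)&\iff\neg\exists z\,\bigl[y<z\land\mathrm{opp}(x,z)\land\mathsf{In}^t(y,z)\land\mathsf{Le}^t(y+1,z)\land\mathsf{Eq}^t(x,z)\bigr],\\
\mathsf{Clash}^{t+1}(x,y)&\iff\neg\exists z\,\bigl[z=x\land\mathsf{Ok}^t(y,z)\bigr],\\
\mathsf{Eq}^{t+1}(x,y)&\iff\neg\exists z\,\bigl[x<z\land\mathrm{dig}(z)\land\mathsf{In}^t(x,z)\land\mathsf{Le}^t(x+1,z)\land\mathsf{Clash}^t(y,z)\bigr].
\end{aligned}$$

Let $t\ge2h+2$, and let $x,y$ be heads. By (6), $\mathsf{Eq}^{t+3}(x,y)$ fails exactly when there are children $x'$ of $x$ and $y'$ of $y$ with $\mathrm{opp}(x',y')$ and $\mathsf{Eq}^t(x',y')$.

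It follows by induction on $j$ that $\mathsf{Eq}^t$ is equality of values on heads of level $j$ whenever $t\ge2h+5+3j$. In particular, $\mathsf{Eq}^{5h+5}$ correctly compares the values of any two markers.

#### Eliminating repeated subformulas

Unfolding the five rules would give a formula of exponential length. We avoid this with the classical device of merging several uses of a formula under one universal quantifier [5, 16]. To stay within four variables, we store the name of a relation in the position of its first argument. Passing to the binary alphabet provides room for it.

Replace the $i$th letter of $\Delta$, for $1\le i\le|\Delta|$, by the block
$$11\,0^i\,1\,0^{|\Delta|+1-i}.$$
Let $w_X$ be the image of $U_X$. All blocks have the same length, which is at least five, and each cell of $X$ affects a single block. Thus $X\mapsto w_X$ is a layout of length $O(N^\ell\log^2N)$.

A position $x$ of $w_X$ lies in a block $\bar x$, which is a position of $U_X$. It also has an *offset* in that block, counted from $1$. The factor $11$ occurs only at the beginnings of blocks. Hence fixed $\mathrm{FO}^3$ formulas can test the offset of $x$, the letter at $\bar x$, and the relations $\bar x=\bar y$, $\bar x<\bar y$ and $\bar y=\bar x+1$.

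Number our relations $R_1,\dots,R_5$, with $R_5=\mathsf{Eq}$. Every rule has the shape
$$R_i^{t+1}(x,y)\iff\neg\exists z\,\Bigl[\gamma_i(x,y,z)\land\bigwedge_{(j,\tau)\in C_i}R_j^t(\tau,z)\Bigr].$$
Here $C_i$ is a fixed finite set, and each $\tau$ is one of the terms $x$, $y$, $x+1$, $y+1$. The condition $\gamma_i$ is a Boolean combination of tests on letters, order and successor. It guarantees that the positions denoted by these terms exist.

We use two fixed formulas over $w_X$.

- The formula $\gamma(x,y,z)$ says that $x$ has some offset $i\le5$ and that $\gamma_i(\bar x,\bar y,\bar z)$ holds.
- The formula $\delta(x,y,u)$ says that $x$ has some offset $i\le 5$ and that, for some $(j,\tau)\in C_i$, the position $u$ has offset $j$ and lies in the block $\tau(\bar x,\bar y)$.

Both are Boolean combinations of the tests above, so they can be written with the four names $x,y,z,u$. Let $\Theta_0(x,y)$ be false, and put
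$$\Theta_{t+1}(x,y)=\neg\exists z\,\bigl[\gamma(x,y,z)\land\forall u\,\bigl(\delta(x,y,u)\to\Theta_t(u,z)\bigr)\bigr].$$
Here $\Theta_t(u,z)$ is obtained from $\Theta_t(x,y)$ by exchanging $x$ with $u$, and $y$ with $z$, throughout.

By induction on $t$, if $x$ has offset $i\le5$, then $\Theta_t(x,y)$ holds exactly when $R_i^t(\bar x,\bar y)$ does. Moreover, $\Theta_{t+1}$ contains only one copy of $\Theta_t$. So $\Theta_t$ is an $\mathrm{FO}^4$ formula of length $O(t)$.

### 5.3 From tables to sentences

Let $\mathrm{First}_i(x,u)$ be a fixed $\mathrm{FO}^4$ formula saying that $\bar u$ is the first position after $\bar x$ that carries $\#_i$. Put
$$\mathrm{Same}_{i,j}(x,y)=\exists u\,\exists z\,\bigl[\mathrm{First}_i(x,u)\land\mathrm{First}_j(y,z)\land u\text{ has offset }5\land\Theta_{5h+5}(u,z)\bigr].$$
If $\bar x$ and $\bar y$ begin records, this says that the $i$th counter of the first record equals the $j$th counter of the second. It is an $\mathrm{FO}^4$ formula of length $O(h)$.

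Every tuple in $[N]^\ell$ occurs in some record. So $k$ variables pointing at records can represent any $v\in[N]^K$, with $x_q$ supplying the entries $(q-1)\ell+1,\dots,q\ell$. One more variable suffices to look up the cells of $v$.

For $I\in\mathcal I$, write its $i$th smallest element as $(q(I,i)-1)\ell+r(I,i)$, where $1\le q(I,i)\le k$ and $1\le r(I,i)\le\ell$. Define
$$\begin{aligned}
\varphi_h=\exists x_1\cdots\exists x_k\,\Bigl[\ &\bigwedge_{q=1}^k\bar x_q\text{ carries a record letter}\\
\land\ &\bigwedge_{I\in\mathcal I}\exists x_0\,\Bigl(\bar x_0\text{ carries }\langle I,1\rangle\land\bigwedge_{i=1}^\ell\mathrm{Same}_{i,r(I,i)}(x_0,x_{q(I,i)})\Bigr)\Bigr].
\end{aligned}$$

The conjunct for $I$ says that $X(I,v_I)=1$. Hence $w_X\models\varphi_h$ if and only if $X$ has a solution. Since $k+1\ge4$, each copy of $\mathrm{Same}$ can reuse names among $x_0,\dots,x_k$. The number of copies is the constant $m\ell$. So $\varphi_h$ is an $\mathrm{FO}^{k+1}$ sentence of length $O(h)$.

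Any sentence equivalent to $\varphi_h$ satisfies (3). For large $h$, the length of our layout lies between $N$ and $N^\ell\log^3N$. By Theorem 13, every $\mathrm{FO}^k[\mathrm{Num}]$ sentence equivalent to $\varphi_h$ then has size at least
$$\log\log N=\mathsf{Tow}(h-2).$$
Shifting $h$ by a constant that depends on $k$ gives the lower bound of Theorem 6. The matching upper bound was shown in Section 3. ∎

A star-free expression $E$ has an equivalent $\mathrm{FO}^3$ sentence of size $O(|E|)$, as we saw in Section 3. So the case $k=3$ also determines the cost of the McNaughton–Papert theorem.

**Corollary 15.** *In the worst case, the shortest star-free expression equivalent to a first-order sentence of length $n$ has length $\mathsf{Tow}(\Theta(n))$. The lower bound holds for sentences with four variables over a binary alphabet.*

**Observation.** The sentence $\varphi_h$ never checks that its counters are well formed, and the proof uses only the words $w_X$, which all have the same length. Thus the lower bound applies even to sentences that agree with $\varphi_h$ only on words of that one length.

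## References

1. M. Adler and N. Immerman. An $n!$ lower bound on formula size. *ACM Transactions on Computational Logic*, 4(3), 2003.
2. K. Amano. $k$-Subgraph isomorphism on $\mathrm{AC}^0$ circuits. *Computational Complexity*, 19(2), 2010.
3. M. F. Atig, A. Bouajjani, K. Narayan Kumar and P. Saivasan. Model checking branching-time properties of multi-pushdown systems is hard. arXiv preprint, May 2012.
4. T. Cachat and I. Walukiewicz. The complexity of games on higher order pushdown automata. arXiv:0705.0262, 2007.
5. J. Ferrante and C. W. Rackoff. *The Computational Complexity of Logical Theories*. Lecture Notes in Mathematics 718. Springer, 1979.
6. M. Frick and M. Grohe. The complexity of first-order and monadic second-order logic revisited. *Annals of Pure and Applied Logic*, 130, 2004.
7. M. Grohe and N. Schweikardt. Comparing the succinctness of monadic query languages over finite trees. *RAIRO Theoretical Informatics and Applications*, 38(4), 2004.
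8. M. Grohe and N. Schweikardt. The succinctness of first-order logic on linear orders. *Logical Methods in Computer Science*, 1(1), 2005.
9. J. Håstad. Almost optimal lower bounds for small depth circuits. In *STOC*, 1986.
10. N. Immerman and D. Kozen. Definability with bounded number of bound variables. *Information and Computation*, 83(2), 1989.
11. J. A. W. Kamp. *Tense Logic and the Theory of Linear Order*. PhD thesis, UCLA, 1968.
12. Y. Li, A. Razborov and B. Rossman. On the $\mathrm{AC}^0$ complexity of subgraph isomorphism. *SIAM Journal on Computing*, 46(3), 2017.
13. R. McNaughton and S. Papert. *Counter-Free Automata*. MIT Press, 1971.
14. R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
15. B. Rossman. On the constant-depth complexity of $k$-clique. In *STOC*, 2008.
16. L. J. Stockmeyer. *The Complexity of Decision Problems in Automata Theory and Logic*. PhD thesis, MIT, 1974.
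17. H. Straubing. *Finite Automata, Formal Logic, and Circuit Complexity*. Birkhäuser, 1994.
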